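\documentclass{article}
\usepackage{amsthm}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{parrafo}[theorem]{}

\numberwithin{theorem}{section}
\numberwithin{equation}{theorem}

\DeclareMathOperator{\Max}{\underline{Max}}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Bad}{Bad}
\DeclareMathOperator{\Tie}{Tie}
\DeclareMathOperator{\Cen}{Cen}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\codim}{codim}

\def\O{{\mathcal{O}}}
\def\F{{\mathcal{F}}}
\def\Y{{\mathbf{Y}}}
\def\fa{{\mathfrak{a}}}
\def\fb{{\mathfrak{b}}}
\def\fm{{\mathfrak{m}}}

\title{Desingularization without history over fields of characteristic zero.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

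\begin{abstract}
We show that equivariant embedded desingularization, with smooth and
normally flat centers, can be obtained by iterating one rule which looks
only at the current strict transform and at the ordered set of
exceptional hypersurfaces. The rule commutes with smooth coverings, and
the order cannot be forgotten.

We also construct a local rule, compatible with all regular morphisms,
which looks only at the strict transform and at the relative canonical
divisor.
\end{abstract}

\section*{Introduction.}

Encinas and Villamayor \cite{EV} deduce equivariant embedded
desingularization from an algorithm of principalization. As in the other
constructive forms of Hironaka's theorem \cite{Hi64} (see
\cite{Vi,BM97,EV00,EH,Wl,Ko,BM08,Te}), the choice of a center depends on
the history of the process. One has to remember the steps at which each
of several invariants dropped for the last time.

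Some information besides the strict transform is necessary
(\cite[Claim 3.6.3]{Ko}). For instance, the only symmetric smooth center
at the origin of $x^2=yzt$ is the origin itself, and its blow-up
reproduces the singularity. Abramovich, Temkin and W{\l}odarczyk
\cite{ATW}, and McQuillan \cite{McQ}, removed the history by giving up
smooth centers: they use weighted blow-ups, which lead to stacks (see
\cite{Qu} for a logarithmic version). With smooth centers one can instead
store the history in a structure which travels with the variety, such as
the mobiles of \cite{EH}.

In this paper we keep smooth centers and store no invariants. We prove
that it is enough to know the order in which the exceptional
hypersurfaces appeared, and that this much is necessary (\ref{MainTh} and
\ref{sharp}). The rule obtained in this way commutes with surjective
smooth morphisms. We then construct a second rule which commutes with all
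regular morphisms, open immersions included. It reads an integer attached
to each exceptional hypersurface. These integers may be assigned by any
convention fixed in advance and independent of the singularities; one may
take the coefficients of the Jacobian divisor of the composed blow-ups.
Both rules give all the conclusions of \cite{EV}, for any reduced
subscheme, together with normal flatness along the centers.

The second rule depends on one universal choice, whose existence we
obtain from Baire's theorem, so it is not explicit. We do not know if a
rule can use only the order and still commute with open immersions.

Section 2 contains classical material, due to Hironaka, Villamayor, and
Bierstone and Milman. The idea of treating the oldest components first,
and of resolving a closed set before blowing it up, is taken from
\cite{CJS} (compare also \cite{Te}). The procedure in \ref{transv} is
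related to the methods of \cite{Sz,BDMV} for preserving normal crossings.
What is new is the way in which hypersurfaces are declared old or young,
in \ref{procP}, and the proof that this leads to a finite process.

\section{Embedded desingularization.}

Throughout, $W$ is smooth, pure dimensional and of finite type over a
field of characteristic zero. Morphisms need not respect the ground
field. Points are closed points, and closed sets carry the reduced
structure. Finite sets $S$ of positive integers are totally ordered by
the number $\langle S\rangle=\sum_{m\in S}2^m$, and $\max\emptyset=0$.

\begin{definition}
A \emph{pair} $(W,E)$ is given by a sequence $E=(H_1,H_2,\ldots)$ of
smooth hypersurfaces in $W$, possibly disconnected and almost all empty.
Setting $E(a)=\{m\mid a\in H_m\}$, we require that local equations $x_m$
of the $H_m$, $m\in E(a)$, be part of a regular system of parameters at
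each point $a$.

A closed set $Y$ is \emph{permissible} at $a\in Y$ if it is defined by
some members of a regular system of parameters containing these $x_m$.
The points where this fails form a closed, nowhere dense subset $\Bad(Y)$
of $Y$. A \emph{triple} $(W,E,X)$ is a pair together with a nowhere dense
closed set $X\subset W$.
\end{definition}

\begin{parrafo}\label{numbering}
\textbf{Transformations.} Let $Y$ be permissible, of codimension at least
two. Blow up $Y$, and take the strict transforms of the $H_m$ and of $X$.
To obtain a pair we must number the exceptional divisor, and we consider
two ways of doing so.

In the \emph{chronological case} it becomes $H_{j+1}$, where $j$ is the
largest number in use. We put $\Tie(Y)=\emptyset$.

In the \emph{clock case} we fix any function $\omega(S,p)$, of a finite
set $S$ and an integer $p\geq2$, with integer values
$\omega(S,p)>\max S$. For a component $Z$ of $Y$ put
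\[
\omega(Z)=\omega(\{m\mid Z\subset H_m\},\codim Z),\qquad
\Tie(Y)=\bigcup_Z Z\cap H_{\omega(Z)} .
\]
The exceptional divisor over $Z$ is added to $H_{\omega(Z)}$.

In both cases we call $Y$ a \emph{center} if $\Tie(Y)=\emptyset$. The
result is then again a pair, and we speak of a \emph{transformation}.

Two examples of clocks are $1+\max S$ and $p-1+\sum_{m\in S}m$. With the
second one, and starting from $E_0=\emptyset$, the divisor $\sum mH_m$ on
$W_i$ is the relative canonical divisor $K_{W_i/W_0}$. So in this case
giving $E_i$ is the same as giving $K_{W_i/W_0}$.
\end{parrafo}

\begin{theorem}\label{MainTh}
\textbf{Embedded desingularization without history.}
Fix the chronological numbering or a clock. There is a rule which assigns
to each triple a center $\Y(W,E,X)\subset\Bad(X)$, non-empty if $\Bad(X)$
is, with the following properties. For any triple $(W_0,E_0,X_0)$, the
sequence of transformations with centers
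\[ Y_i=\Y(W_i,E_i,X_i) \]
stops after finitely many steps, say with $\Pi:W_\ell\to W_0$, and:
\begin{description}
\item[(i)] $\Pi$ is an isomorphism over $W_0\setminus\Bad(X_0)$. If
$E_0=\emptyset$, it identifies the complement of $E_\ell$ with
$W_0\setminus\Sing(X_0)$.
\item[(ii)] $X_\ell$ is regular and has normal crossings with $E_\ell$.
\item[(iii)] Any action of a group on $(W_0,E_0,X_0)$ lifts uniquely to
the whole sequence.
\item[(iv)] $X_i$ is normally flat along $Y_i$, and
$Y_i\subset\Sing(X_i)$ whenever $X_i$ is singular.
\item[(v)] In the chronological case, $\Y$ depends on the numbering only
through the order of the non-empty $H_m$, and it commutes with surjective
smooth morphisms.
\item[(vi)] In the clock case,
$\Y(\phi^*(W,E,X))=\phi^{-1}\Y(W,E,X)$ for every regular morphism
$\phi:W'\to W$ such that the right hand side is not empty. Hence the
whole sequence commutes with regular morphisms, up to empty centers.
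\end{description}
\end{theorem}

\begin{proof}
See \ref{ProofMain}.
\end{proof}

\begin{proposition}\label{sharp}
No rule which commutes with surjective smooth morphisms and satisfies
\textup{(iv)} can desingularize every triple with $E_0=\emptyset$, if it
depends only on $X$ and on the union of the $H_m$.
\end{proposition}

\begin{proof}
We modify the example above, which is discussed in \cite{ATW}. Put
$f=x^2-yzt$, and let $X_0\subset\mathbb{A}^4$ be given by
$f\cdot(y^3+z^2+yt)$. Blow up the origin three times, passing to the
charts of $y$, $z$ and $t$ in turn. The strict transforms are
\[ f\cdot(y+z^2+t),\qquad f\cdot(y+z+t),\qquad f\cdot(y+z+1). \]
At each of the three origins which we blew up, the multiplicity is larger
than at all nearby points. So (iv) forces these blow-ups, and the rule
reaches a point near which $X=\{f=0\}$ and $\bigcup H_m=\{yzt=0\}$.

Let $U$ be a small neighborhood of this point, stable under the
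permutations of $y,z,t$. Each permutation defines a covering
$W\sqcup U\to W$, and all these coverings induce the same data. Therefore
the first center through the point is symmetric in $y,z,t$. It is smooth
and lies in $\Sing(X)$, the union of three axes, so locally it is the
point itself. Its blow-up reproduces the same situation.
\end{proof}

\section{Basic objects and loci.}

\begin{parrafo}
\textbf{Tests.} Let $A$ be a union of components of $E$, which we call
\emph{young}. A \emph{test} is a morphism $\pi:W'\to W$ of one of the
following kinds:
\begin{description}
\item[a)] a smooth morphism;
\item[b)] a \emph{splitting}
$W'=\{x=x'x''\}\subset W\times\mathbb{A}^2$, where $x$ is a function
whose divisor is smooth and contained in $A$;
\item[c)] the blow-up of a permissible closed set.
\end{description}
On $W'$ we take the inverse images of $E$ and $A$, and in c) we add the
exceptional divisor to both. The numbering plays no role in tests.

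A \emph{locus} $\F$ attaches closed sets $F=F_0\subset W$,
$F_1\subset W_1,\ldots$ to each sequence of tests in which every set
blown up lies in the corresponding $F_i$. We require that
$F_{i+1}\subset\pi^{-1}(F_i)$, with equality except over a set which is
blown up, and that the assignment be compatible with composition of
smooth morphisms and with smooth base change. A locus has an obvious
transform by each of these tests.

We say that $\F$ has \emph{age} $c$ if $A=\bigcup_{m>c}H_m$. Making $A$
smaller only reduces the supply of tests, so $\F$ may also be regarded as
a locus of any larger age.
\end{parrafo}

\begin{definition}
A \emph{basic object} $(V,J,b)$ of codimension $r$ consists of a smooth
closed $V\subset W$ of pure codimension $r$, an ideal $J\subset\O_V$,
possibly zero, and an integer $b\geq1$. We require $V$ to be
\emph{transversal} to $A$: the equations of the components of $A$ through
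a point of $V$ restrict to part of a regular system of parameters on $V$.
Put $\Sing(J,b)=\{a\in V\mid\ord_aJ\geq b\}$.

Under a) and b) we pull back $V$ and $J$. Under c) we take the strict
transform $V'$ and $J'=e^{-b}J\O_{V'}$, where $e$ always denotes the
ideal of the exceptional divisor. The locus of the basic object is given
by $F_0=\Sing(J,b)$ and
$F_{i+1}=\Sing(J_{i+1},b)\cap\pi^{-1}(F_i)$. The intersection of the loci
of $(J,b)$ and $(K,d)$ is the locus of
$(J,b)\cap(K,d)=(J^d+K^b,bd)$.

A \emph{chart} of $\F$ at $a\in F$ is a smooth morphism $\phi$ whose
image contains $a$, together with a basic object whose locus is
$\phi^*\F$. Having a chart of given codimension and age is an open
condition on $a$. It ascends and descends along smooth morphisms, by
fiber products and by composition. Charts transform into charts under
blow-ups.
\end{definition}

\begin{parrafo}\label{HS}
\textbf{The Hilbert-Samuel locus.} For a closed subscheme $Y\subset W$
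put
\[
h(a)=(1-\tau)^{\dim W}\sum_{j\geq0}
\operatorname{length}(\O_{Y,a}/\fm_a^{j+1})\,\tau^j ,
\]
and order these series lexicographically. The function $h$ is
upper-semi-continuous, takes finitely many values, is preserved by smooth
morphisms, and distinguishes regular from singular points. If it is
constant on a smooth $Z\subset Y$, then $Y$ is normally flat along $Z$,
and none of the lengths increases when $Z$ is blown up. A pointwise
decreasing sequence of Hilbert-Samuel functions stabilizes. (See
\cite{Be} and \cite[\S1.3]{BM08}.)

Let $Y$ be reduced and singular, and let $h_0$ be the maximum of $h$ on
$\Sing(Y)$. The \emph{Hilbert-Samuel locus} of $Y$, of age $0$, is given
by
\[
F_0=\Sing(Y)\cap\{h=h_0\},\qquad
F_{i+1}=\pi^{-1}(F_i)\cap\{h\geq h_0\}.
\]
Here $Y$ is pulled back under a) and b), and replaced by its strict
transform under c). A splitting does not lower $h$, being a hypersurface
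section of a product with $\mathbb{A}^2$.
\end{parrafo}

\begin{parrafo}\label{known}
\textbf{Two known theorems.} We use the following results, both for
$A=\emptyset$.
\begin{description}
\item[K1] (Maximal contact.) If $(V,J,b)$ has codimension $r$ and
$\ord_aJ=b$, then its locus has a chart of codimension $r+1$ at $a$
(\cite[\S4]{BM97}, \cite[Corollaries 4.1 and 4.2]{BM08}).
\item[K2] (Presentation of the Hilbert-Samuel function.) A Hilbert-Samuel
locus has a chart of codimension $0$ at each of its points
(\cite[Chapter III]{BM97}, extending \cite{Hi77}; see also
\cite[\S1.3]{BM08} and \cite[\S6]{BMT}).
\end{description}
Bierstone and Milman use three tests: admissible blow-ups, products with
a line, and blow-ups of the intersection of two young hypersurfaces,
under which everything is pulled back. A splitting is an open subset of
the second test followed by the third, and a smooth morphism is locally
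\'etale over a product with lines. \'Etale morphisms may be inserted at
any stage, since their proofs proceed one test at a time, through
conditions in the complete local ring of the point under consideration.
\end{parrafo}

The next lemma is due to Hironaka for $\mu$, and to Bierstone and Milman
for $\mu_H$.

\begin{lemma}\label{trick}
Let $(V,J,b)$ be a chart of $\F$ of codimension $r$. After any sequence
of tests, and at any $a\in F_i$, the numbers
\[
\mu(a)=\ord_a(J_i)/b,\qquad \mu_H(a)=\ord_{H\cap V_i}(J_i)/b
\quad(H\ni a\text{ young})
\]
depend only on $\F$ and $r$.
\end{lemma}

\begin{proof}
Two charts can be compared on their fiber product, so it suffices to
express these numbers through the locus. Multiply by $\mathbb{A}^1$ and
blow up $j$ times the point over $(a,0)$ on the strict transform of
$\{a\}\times\mathbb{A}^1$. Let $D$ be the last exceptional divisor. It
cuts the transform of $V$ in an irreducible divisor, along which the
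transform of $J$ has order $j(\mu(a)-1)b$. This order is at least $b$
exactly when $F\cap D$ has codimension $r+1$. If so, pass to an open set
where $F\cap D$ is permissible and not empty, and blow it up. This
reproduces the situation, with the order lowered by $b$. The operation
can thus be performed exactly $\lfloor j(\mu(a)-1)\rfloor$ times, and
these numbers determine $\mu(a)$, also when it is infinite.

Next split a local equation of $H$ repeatedly, as $x=x_0x_1\cdots x_j$.
If $a_j$ is the point over $a$ at which all the factors vanish, then
$\mu_H(a)=\lim\mu(a_j)/(j+1)$.
\end{proof}

\begin{parrafo}\label{operations}
\textbf{Two operations on loci.} Suppose that $\F$ has charts of
codimension $r$ and age $c$ at all points of $F\neq\emptyset$.

Let $O$ be the largest of the sets $E(a)\cap[1,c]$, $a\in F$. Intersect
each $F_i$ with the strict transforms of the $H_m$, $m\in O$. This gives
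a locus $\F^O$, with charts
$(J,b)\cap\bigcap_{m\in O}(x_m|_V,1)$. A hypersurface $H_m$ with
$m\leq c$ either contains $F^O$ or is disjoint from it.

Now let $(V,J,b)$ be a chart of $\F^O$. Where $J\neq0$ write $J=MN$, with
$M$ a monomial in the components of $A\cap V$, and $N$ divisible by none
of them. On $F^O$ put
\[ \nu(a)=\ord_a(N)/b=\mu(a)-\sum\nolimits_H\mu_H(a), \]
and $\nu(a)=\infty$ where $J=0$. This function is upper-semi-continuous,
and by \ref{trick} it does not depend on the chart. Write $\nu$ for its
maximum.

Assume that $0<\nu<\infty$. On a chart where the maximum is attained put
$d=\nu b$, and consider $(N,d)$ if $d\geq b$, or $(N,d)\cap(M,b-d)$ if
$d<b$. The singular set of this object is the set where $\nu(a)=\nu$.
Along its tests $J_i=M_iN_i$, where $M_i$ is multiplied by $e^{d-b}$ at
each blow-up. The exponents of $M_i$, divided by $b$, are determined by
the initial $\mu_H$, by $\nu$ and by the tests. A point over the previous
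set of the locus belongs to the new one exactly when it lies in $F^O_i$
and
\[
\mu(a)-\ord_a(M_i)/b\geq\nu,\qquad \ord_a(M_i)/b\geq1-\nu .
\]
By \ref{trick} these conditions do not depend on the chart. So we obtain
a locus $\F^\nu$ on $W$, of age $c$. By \textbf{K1}, it has charts of
codimension $r+1$ when it is given a sufficiently large age.

Consider a transformation with center in $F^\nu$ which creates only
numbers $>c$. The sets $E(a)\cap[1,c]$ do not grow. Since $N$ has order
$d$ at every point of the center, $e^{-d}N$ is the non-monomial part of
the transform of $J$, and has order at most $d$ over the center. Hence
$(O,\nu)$ does not increase lexicographically. While it stays the same,
the formation of $\F^O$ and $\F^\nu$ commutes with the transformation.
\end{parrafo}

\section{Locality.}

This section is needed only in the clock case.

\begin{definition}
Consider some kind of data $D$ on pairs, with an associated closed set
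$S(D)$, both of which pull back under smooth morphisms. A
\emph{selection} assigns to $D$ a closed set $C(D)\subset S(D)$, so that:
\begin{description}
\item[S1] $C(\phi^*D)=\phi^{-1}C(D)$ for every smooth $\phi$ with
$\phi^{-1}C(D)\neq\emptyset$.
\item[S2] If we remove $C(D)$ from $W$ and repeat, then $S(D)$ is
exhausted in finitely many steps.
\end{description}
\end{definition}

\begin{parrafo}\label{selections}
Selections will be built in three ways.

1) Take the set $\Max g$ where a function $g$ on $S(D)$ is maximal. Here
$g$ is upper-semi-continuous, takes finitely many values, and is
preserved by smooth morphisms. It may be the characteristic function of a
closed subset.

2) Follow a selection by a second selection within its result. The second
may use the maximal values found by the first, and data canonically
derived from them. If the final set has non-empty inverse image, so does
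the intermediate one, and \textbf{S1} follows. By \textbf{S1} for open
immersions, the intermediate set is exhausted before anything else is
selected, and \textbf{S2} follows.

3) Let $U$ be an open set, included in the data, with $S(D)\cap U$ dense
in $S(D)$. Make a selection $C$ on $U$ and take its closure. Then
\textbf{S1} holds because smooth morphisms are open, and \textbf{S2}
because $\overline{C}\cap U=C$.
\end{parrafo}

Put $\lambda(a)=\max E(a)$. If $a'$ lies over a point $a$ of a component
$Z$ of a center, and $S$ is the set of numbers of the hypersurfaces
containing $Z$, then
$E(a')\supset(E(a)\setminus S)\cup\{\omega(Z)\}$, where
$\omega(Z)\notin E(a)$ and $\omega(Z)>\max S$. Thus
\[
\lambda(a')\geq\lambda(a),\qquad
\langle E(a')\rangle>\langle E(a)\rangle .
\]

\begin{lemma}\label{advance}
Consider a sequence of transformations of a locus, whose centers are
given by a fixed selection. For any $t$, only finitely many centers meet
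the open sets $\{\lambda<t\}$.
\end{lemma}

\begin{proof}
We show, by induction on $s$, that only finitely many centers $Y_i$ meet
the open sets $U_i=\{a\in W_i\mid\langle E(a)\rangle\leq s\}$. For large
$i$, the induction hypothesis gives $\langle E(a)\rangle=s$ on
$Y_i\cap U_i$. Then $U_{i+1}$ is identified with $U_i\setminus Y_i$,
together with all the data. By \textbf{S1}, each non-empty $Y_i\cap U_i$
is the set selected on $U_i$. By \textbf{S2}, this happens finitely many
times.
\end{proof}

\section{The choice of centers.}

We define several procedures, each of which picks a non-empty closed
subset of a given non-empty closed set. The index $q\geq1$ records the
depth of the recursion. In the clock case we fix a \emph{schedule}
$\theta$, namely a set $\theta_{q,r}$ of positive integers for each
$q\geq1$ and $r\geq0$. It is arbitrary for the moment.

\begin{parrafo}\label{monomial}
\textbf{The monomial situation.} Let $F$ be a closed set contained in the
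$H_m$ for $m$ in a finite set $O$. Suppose we are given locally constant
exponents $\alpha_m\in\frac1b\mathbb{Z}_{\geq0}$ on $F\cap H_m$, for
$m\notin O$. We speak of a monomial situation if, locally on a smooth
covering,
\[
F=\Bigl\{a\in V\Bigm|\sum_{m\in E(a)\setminus O}\alpha_m\geq1\Bigr\},
\]
where $V$ is smooth, of a fixed codimension, and transversal to the
$H_m$, $m\notin O$.

Write $\alpha_S=\sum_{m\in S}\alpha_m$. Among the subsets
$S\subset E(a)\setminus O$ which are minimal for inclusion with
$\alpha_S\geq1$, let $\gamma(a)$ be the one with largest
$\langle S\rangle$. Then $\Max\gamma$ is locally
$V\cap\bigcap_{m\in S}H_m$, so it is permissible.
\end{parrafo}

\begin{parrafo}\label{procP}
\textbf{Loci.} A \emph{$(q,r)$-locus} is a locus $\F$, of some age $c_0$,
such that:
\begin{itemize}
\item it is a Hilbert-Samuel locus, or it is covered by charts of age
$c_0$;
\item for a sufficiently large age, it is covered by charts of
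codimension $r$;
\item $F$ has codimension $>q$ after any sequence of smooth morphisms and
of transformations with centers in the locus;
\item in the chronological case $c_0$ is at most the largest number in
use, and in the clock case $\lambda\geq c_0$ on $F$.
\end{itemize}
By the last condition, centers in $F$ create only numbers $>c_0$. We
define two closed sets $P_{q,r}$ and $R_{q,r}$ together.

If $\F$ is covered by charts of codimension $r$ and age $c$, put, with
the notation of \ref{operations},
\[
R_{q,r}(\F,c)=
\begin{cases}
\{a\in F^O\mid\nu(a)=\infty\}&\text{if }\nu=\infty,\\
P_{q,r+1}(\F^\nu)&\text{if }0<\nu<\infty,\\
\Max\gamma&\text{if }\nu=0.
\end{cases}
\]
In the last case $F^O$ is in the monomial situation, with
$\alpha_m=\mu_{H_m}$.

\emph{Chronological case.} Let $c\geq c_0$ be the least age for which
$\F$ is covered by charts of codimension $r$. Put
$P_{q,r}(\F)=R_{q,r}(\F,c)$.

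\emph{Clock case.} Let $t<t^+$ be the consecutive elements of
$\theta_{q,r}\cup\{0,\infty\}$ with $t\leq\min_F\lambda<t^+$, and put
\[ U=\{\lambda<t^+\},\qquad c=\max(c_0,t). \]
Let $C$ be the set of points of $F\cap U$ having no chart of codimension
$r$ and age $c$. If there are no such points, let instead
$C=R_{q,r}(\F|_U,c)$. Define $P_{q,r}(\F)$ to be the closure of $C$ in
$W$.

In both cases $c$ satisfies the condition imposed on $c_0$, so $\F^\nu$
is a $(q,r+1)$-locus. The recursion stops, because $F\neq\emptyset$
forces $r\leq\dim W$.
\end{parrafo}

\begin{parrafo}\label{transv}
\textbf{Transversality.} Let $V=\bigcap_{m\in\Sigma}H_m$, and let
$\fa\subset\O_V$ be an ideal. At a zero $a$ of $\fa$, let $\rho_\fa(a)$
be the dimension of the image of $\fa$ in
\[ \fm_a/(\fm_a^2+(x_m)_{m\in E(a)}). \]
Fix $s$ such that $\rho_\fa\geq s$ at all zeros, and let $B$ be the
closed set of zeros where $\rho_\fa=s$. Near $a\in B$ choose
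$z_1,\ldots,z_s\in\fa$ with independent images. They define a smooth
$L\subset V$, transversal to the $H_m$, $m\notin\Sigma$.

Under a transformation with center in $B$ we replace $\fa$ by
$e^{-1}\fa\O_{V'}$. This ideal contains that of the strict transform of
$L$, so the inequality $\rho\geq s$ persists. We assume that $B$ has
codimension $>q$ after any sequence of such transformations and of smooth
morphisms, and we define a set $T_q(\Sigma,\fa,s)\subset B$.

If $\fa|_L=0$ near $a$, put $d(a)=\infty$. Otherwise write $\fa|_L=MN$,
with $M=\prod_{m\notin\Sigma}x_m^{\alpha_m}$ and $N$ divisible by none of
these $x_m$, and put
\[ d(a)=\ord_aN,\qquad \fb=(\fa:M)=I(L)+N . \]
Nothing here depends on $L$. Indeed, the sets $L\cap H_m$ with
$\alpha_m>0$ are the components of the zero scheme of $\fa$ through $a$
which have codimension $s+1$ in $V$ and lie in some $H_m$,
$m\notin\Sigma$, and the $\alpha_m$ are their multiplicities. Moreover
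\begin{equation}\label{length}
\ord_aN\geq j\iff
\operatorname{length}\O_V/(\fb+\fm_a^j)
=\operatorname{length}\O_L/\fm_a^j ,
\end{equation}
and the last length depends only on $\dim L$. The components just
mentioned lie in $B$. So when $d(a)$ is finite on $B$, the ideal $\fb$
extends to $V$ by setting $\fb=\fa$ outside $B$.

Let $d$ be the maximum of $d(a)$ on $B$. For finite $d$, let
$B^*\subset B$ be the set of zeros of $\fb$ with $\rho_\fb=s$. There are
four cases.
\begin{description}
\item[T1] If $d=\infty$, let $T_q$ be the set where $d(a)=\infty$.
Locally it is $L$.

\item[T2] If $2\leq d<\infty$, the basic objects $(L,N,d)$ define a locus
$\F$ of age $\max\Sigma$, with $F=\{a\in B\mid d(a)=d\}$. In fact, along
tests, the ideal $I(L_i)+N_i$ is pulled back under a) and b), and under
c) it becomes $((I(L_i)+N_i)\O_{V_{i+1}}:e^d)$. So it does not depend on
$L$, and by (\ref{length}) it determines $\Sing(N_i,d)$. Put
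$T_q=P_{q,|\Sigma|+s}(\F)$.

\item[T3] If $d\leq1$ and $B^*\neq\emptyset$, then at a point of $B^*$
the ideal $N$ has order one and lies in $\fm_a^2+(x_m)_{m\in E(a)}$.
Hence $E(a)\neq\Sigma$. Let $m\notin\Sigma$ be the least number such that
$H_m$ meets $B^*$, and put
$T_q=T_q(\Sigma\cup\{m\},\fb|_{V\cap H_m},s)$. The set $B$ of these new
data is $B^*\cap H_m$.

\item[T4] If $d\leq1$ and $B^*=\emptyset$, then $B$ is locally the zero
set of $M$ in $L$. This is a monomial situation with $O=\Sigma$, and we
put $T_q=\Max\gamma$.
\end{description}
\end{parrafo}

\begin{parrafo}\label{center}
\textbf{Closed sets.} Let $Y$ be a closed set of codimension $\geq q$,
with $\Bad(Y)\neq\emptyset$. We define $\Phi_q(Y)\subset\Bad(Y)$.

If $Y$ is singular, its Hilbert-Samuel locus $\F$ is a $(q,0)$-locus by
\textbf{K2}. Put $\Phi_q(Y)=P_{q,0}(\F)$.

If $Y$ is smooth, attach to each component the couple $(\Sigma,p)$, where
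$\Sigma$ is the set of numbers of the hypersurfaces containing it and $p$
is its codimension. Take the lexicographically largest couple among the
components which meet $\Bad(Y)$. Let $\fa$ be the ideal, in
$\bigcap_{m\in\Sigma}H_m$, of the union of the components with this
couple. This union is permissible exactly where $\rho_\fa=p-|\Sigma|$.
Put $\Phi_q(Y)=T_q(\Sigma,\fa,\min\rho_\fa)$.

Finally, for any closed set $Y$ of codimension $\geq q\geq2$, put
\[
\Cen_q(Y)=
\begin{cases}
\Cen_{q+1}(\Phi_q(Y))&\text{if }\Bad(Y)\neq\emptyset,\\
\Cen_{q+1}(\Tie(Y))&\text{if }\Bad(Y)=\emptyset,\ \Tie(Y)\neq\emptyset,\\
Y&\text{otherwise.}
\end{cases}
\]
The recursion stops for reasons of dimension. The result is a center
contained in $Y$, non-empty if $Y$ is. Our rule is
\begin{equation}\label{rule}
\Y(W,E,X)=\Cen_2(\Phi_1(X)),
\end{equation}
and $\Y=\emptyset$ if $\Bad(X)=\emptyset$.
\end{parrafo}

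\begin{parrafo}\label{properties}
\textbf{Properties of the rule.} In the chronological case each
definition above commutes with surjective smooth morphisms, and uses the
numbers only by comparing them.

In the clock case all the procedures are selections. Indeed, $P_{q,r}$
first selects $\overline{F\cap U}$. This is the set where the value of
$t$, computed on a small neighborhood of the point, is minimal, so it is
of type 1) in \ref{selections}. It is followed by a step of type 3).
Every other step passes to the set where a function is maximal, or calls
another procedure on the set already selected.
\end{parrafo}

\section{Finiteness.}

\begin{parrafo}
Fix the dimension $n$ of $W$. To \emph{run} one of the procedures
$R_{q,r}$, $P_{q,r}$, $T_q$, $\Phi_q$ or $\Max\gamma$ means to blow up
$\Cen_{q+1}$ of its value, to transform its data, and to repeat until the
closed set in which it selects is empty. Consider the statements:
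\begin{description}
\item[$\mathbf{P}(q,r)$] The run of $P_{q,r}$ on any $(q,r)$-locus is
finite.
\item[$\mathbf{C}(q)$] If $Y$ has codimension $\geq q$, and we repeatedly
blow up $\Cen_q(Y)$ and replace $Y$ by its strict transform, then $Y$
becomes empty.
\end{description}
They are trivial if $q>n$, and so is the first one if $r>n$.
\end{parrafo}

\begin{lemma}\label{finM}
In a monomial situation, the run of $\Max\gamma$ is finite.
\end{lemma}

\begin{proof}
Since $\Max\gamma$ is permissible, only the operation $\Tie$ intervenes
in the center. Each component of the center is therefore locally
$V\cap\bigcap_{m\in S\cup S'}H_m$. Here $S$ is the maximal value of
$\gamma$, and $S'$ consists of at most $n$ numbers $>\max S$, obtained
from $O\cup S$ by iterating the clock. In the chronological case
$S'=\emptyset$. Call $S\cup S'$ the \emph{type} of the component. After
the blow-up the situation is again monomial, and the new exponent is
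$\alpha_S+\alpha_{S'}-1$.

By the choice of $S$, no minimal set contains a number $>\max S$. So for
$i\in S$ the set $(S\setminus\{i\})\cup S'$ contains no minimal set, and
its exponents add up to less than $1$. That is,
\begin{equation}\label{smaller}
\alpha_S+\alpha_{S'}-1<\alpha_i\qquad\text{for all }i\in S.
\end{equation}

We claim that each type $I$ occurs finitely many times. The possible
components of type $I$ are the components of
$F\cap\bigcap_{m\in I}H_m$ of codimension $|I|+\codim V$. They are finite
in number, and each one disappears when it is blown up. New ones arise
only in an exceptional divisor whose number is in $I$, hence only from a
type $I'$ with $\max I'<\max I$. The claim follows by induction on
$\max I$.

Suppose that the run is infinite. By (\ref{smaller}) the exponents lie in
a finite set. Let $\beta$ be the largest one which is created infinitely
often. When $\beta$ is created, all members of $S$ have exponents
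$>\beta$. Such exponents are created finitely many times, so the numbers
in $S$ are bounded, and hence so are those in $S'$. Thus some type occurs
infinitely often, against the claim.
\end{proof}

\begin{lemma}\label{finR}
Assume $\mathbf{C}(q+1)$ and $\mathbf{P}(q,r+1)$. Let $\F$ be a
$(q,r)$-locus covered by charts of codimension $r$ and age $c$, where $c$
satisfies the condition imposed on $c_0$ in \ref{procP}. Then the run of
$R_{q,r}(\F,c)$, with $c$ fixed, is finite.
\end{lemma}

\begin{proof}
All new numbers are $>c$, so the charts persist and $O$ does not
increase. We may assume that $O$ is constant. Finitely many charts cover
$F^O$, so the finite values of $\nu$ have a common denominator. It is
then enough to see that each value of $\nu$ lasts finitely many steps and
is followed by a smaller one.

If $\nu=\infty$, the selected set is on each chart a union of components
of $V$. It is replaced by its strict transform at each step, and
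$\mathbf{C}(q+1)$ applies. If $0<\nu<\infty$, then by \ref{operations} we
are running $P_{q,r+1}$ on $\F^\nu$. If $\nu=0$, we use \ref{finM}.
\end{proof}

\begin{lemma}\label{finT}
Assume $\mathbf{C}(q+1)$, and $\mathbf{P}(q,r)$ for all $r$. Then the
runs of $T_q$ and $\Phi_q$ are finite, and $\mathbf{C}(q)$ holds if
$q\geq2$.
\end{lemma}

\begin{proof}
For $T_q$ we use descending induction on $|\Sigma|$. Case \textbf{T1}
ends by $\mathbf{C}(q+1)$. In case \textbf{T2} the ideal $N$ is replaced
by $e^{-d}N$, whose order is at most $d$. So we are running
$P_{q,|\Sigma|+s}$ until $d$ drops. We thus reach $d\leq1$.

In case \textbf{T3} the centers lie in $B^*\cap H_m$, and $N$ has order
one along them. Hence $d\leq1$ persists, $\fb$ is replaced by
$e^{-1}\fb$, the new $B^*$ lies over the old one, and the new numbers are
$>m$. By induction $B^*\cap H_m$ becomes empty, and then $m$ increases.

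Suppose that $m$ exceeds all the numbers which were in use when case
\textbf{T3} began, and take $a\in B^*$. At the image of $a$ at that
moment, $\fb$ contained $z_1,\ldots,z_s$ and an element of order one on
$L$. These define a smooth subscheme of codimension $s+1$ in $V$. Its
successive strict transforms contain the centers, their ideals lie in the
transforms of $\fb$, and they are transversal to the exceptional divisors
created since then. Apart from those in $\Sigma$, no other hypersurface
passes through $a$. So $\rho_\fb(a)>s$, a contradiction. Therefore $B^*$
becomes empty.

In case \textbf{T4}, at each point of $B$, the ideal $N$ is either the
unit ideal or contains an element defining a hypersurface of $L$
transversal to the $H_m$, $m\notin\Sigma$. The centers are locally
intersections of $L$ with some of these $H_m$. So $N$ is simply pulled
back, it keeps this property, and \ref{finM} applies.

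Now run $\Phi_q$. While $Y$ is singular, $\mathbf{P}(q,0)$ removes the
value $h_0$ from the finite set of values of $h$ on $\Sing(Y)$, and only
values with pointwise smaller Hilbert-Samuel function are added. By
\ref{HS} this can happen only finitely often, so $Y$ becomes smooth. It
then stays smooth, its components keep their couples $(\Sigma,p)$, and
$e^{-1}\fa$ is the ideal of the strict transform. Each run of $T_q$
raises $\min\rho_\fa$, so $Y$ becomes permissible.

For $\mathbf{C}(q)$ we may now assume that $Y$ is permissible. It remains
so under transformations with centers in $\Tie(Y)$. The numbers created
over a component $Z$ exceed $\omega(Z)$, and $\omega(Z)$ does not change.
Hence $\Tie(Y)$ is replaced by its strict transform, and it becomes empty
by $\mathbf{C}(q+1)$. The next center is $Y$ itself.
\end{proof}

In particular, $\mathbf{C}(q+1)$ follows from the statements
$\mathbf{P}(q',r')$ with $q'>q$. We now prove all of these by descending
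lexicographic induction.

\begin{proposition}\label{finA}
In the chronological case, $\mathbf{P}(q,r)$ holds for all $q$ and $r$.
\end{proposition}

\begin{proof}
Each new number exceeds the age $c$ chosen in \ref{procP}, so charts of
age $c$ transform into charts of age $c$. Thus $c$ does not increase
along the run. In an infinite run it would eventually be constant,
contradicting \ref{finR}.
\end{proof}

\begin{proposition}\label{finB}
In the clock case there is a schedule for which $\mathbf{P}(q,r)$ holds
over $\mathbb{Q}$, for all $q$ and $r$ and in all dimensions.
\end{proposition}

\begin{proof}
The set of schedules is a countable product of copies of $\{0,1\}$, so
Baire's theorem applies to it. It suffices to fix $n$, and to show by
descending induction on $(q,r)$ that $\mathbf{P}(q,r)$ holds on a
countable intersection of dense open sets.

Up to isomorphism there are countably many $(q,r)$-loci over
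$\mathbb{Q}$, since each is determined by a closed set or by finitely
many charts. Fix one of them, say $\F$, and let $\Omega$ be the set of
schedules for which its run is finite. A finite run involves only numbers
below some bound, and depends only on the part of the schedule below that
bound. So $\Omega$ is open. We must show that it is dense.

Prescribe finitely many entries of the schedule. By induction we can
extend them to a schedule satisfying $\mathbf{P}(q',r')$ for all
$(q',r')>(q,r)$. These statements do not involve $\theta_{q,r}$. So we
may further assume that $\theta_{q,r}$ is finite, and that its largest
element $c^*$ exceeds the age of $\F$ and all numbers in use on the pair
carrying $\F$. We claim that the run of $\F$ is now finite.

Suppose not. The number $t$ of \ref{procP} does not decrease, because
$\lambda$ does not. So it is eventually constant.

Assume first that its final value is less than $c^*$. Then $t^+$ is
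finite, and by \ref{advance} the centers eventually miss $U$. From then
on $U$ and $\F|_U$ do not change, nor does the non-empty set $C\subset U$.
The closure of $C$ is thus replaced at each step by its strict transform,
and the center is $\Cen_{q+1}(\overline{C})$. This contradicts
$\mathbf{C}(q+1)$.

Assume now that $t$ reaches $c^*$. Then $U=W$ and $c=c^*$. At the
beginning of the run $\F$ was covered by charts of codimension $r$ with
$A=\emptyset$. Their transforms are charts for which $A$ consists of all
the divisors created during the run. This includes every $H_m$ with
$m>c^*$, so they are charts of age $c^*$. We are therefore running
$R_{q,r}$ with the fixed age $c^*$, which contradicts \ref{finR}.
\end{proof}

\begin{parrafo}\label{ProofMain}
\textbf{Proof of theorem~\ref{MainTh}.}
Consider first the chronological case over any field, and the clock case
over $\mathbb{Q}$ with a schedule as in \ref{finB}. The sequence defined
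by (\ref{rule}) is the run of $\Phi_1$. It is finite by \ref{finT},
together with \ref{finA} or \ref{finB}, and this gives (ii). While $X_i$
is singular the center lies in its Hilbert-Samuel locus, and afterwards
normal flatness is automatic. This gives (iv). Property (v), and property
(vi) for smooth morphisms, were noted in \ref{properties}.

\medskip

We extend the clock case to any field $\mathbf{k}$ by the method of
\cite{BMT}. A \emph{model} of a triple on $W$ is a regular morphism
$f:W\to\mathcal{W}$ which induces it from a triple over $\mathbb{Q}$.
Models exist: descend the triple to a smooth finitely generated
$\mathbb{Q}$-algebra $\Lambda\subset\mathbf{k}$, obtaining
$W\to\mathcal{W}_\Lambda$. Let $\mathcal{Y}_1,\mathcal{Y}_2,\ldots$ be
the finitely many sets successively selected by $\Y$ on $\mathcal{W}$, as
in \textbf{S2}. Define $\Y(W,E,X)$ to be the first non-empty set
$f^{-1}(\mathcal{Y}_j)$, or $\emptyset$ if there is none.

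This does not depend on the model. Indeed, for large $\Lambda$ the
morphism $f$ factors through some $\psi:\mathcal{W}_\Lambda\to\mathcal{W}$.
Since $f$ is regular and $W$ is faithfully flat over the generic fiber of
$\mathcal{W}_\Lambda$, the morphism $\psi$ is smooth along that fiber and
matches the triples there. After localizing $\Lambda$ this holds
everywhere. By \textbf{S1}, the models $\mathcal{W}$ and
$\mathcal{W}_\Lambda$ define the same center, and one $\Lambda$ serves
for any two models.

A regular morphism followed by a model is a model, so (vi) holds.
Transformations commute with regular morphisms. Hence the sequence of
$(W,E,X)$ is the pull-back of the sequence of a model, with the empty
centers omitted. It is therefore finite, and satisfies (ii) and (iv).

\medskip

It remains to check (i) and (iii). Each $Y_i$ lies in $\Bad(X_i)$, and
so, by induction, over $\Bad(X_0)$. If $E_0=\emptyset$, then
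$\Bad(X_0)=\Sing(X_0)$. By (ii) this set is the union of the images of
the centers, and its inverse image is the union of the exceptional
divisors. This proves (i). Finally, by (v) or (vi), an automorphism of
$(W_i,E_i,X_i)$ preserves $Y_i$. It therefore lifts uniquely to the next
triple, which proves (iii). \qed
\end{parrafo}

\end{document}
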